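\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\widetilde{\mathcal A}}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\newcommand{\LO}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\id}{\mathrm{id}}

\newtheorem{teorema}{Theorem}[section]
\newtheorem{prop}[teorema]{Proposition}
\newtheorem{lemma}[teorema]{Lemma}
\newtheorem{cor}[teorema]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[teorema]{Definition}
\newtheorem{oss}[teorema]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Smooth action--angle variables]{Smooth action--angle variables\\ for nonregular commuting Hamiltonians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth, Kolmogorov nondegenerate Hamiltonian with a complete set of commuting first integrals of class $C^1$ has action--angle variables of class $C^\infty$, in any number of degrees of freedom. As a consequence, a Tonelli Hamiltonian on $\T^N$ is smoothly integrable around its Aubry set as soon as its Lax--Oleinik semigroup commutes with those of $N$ continuous convex Hamiltonians that are differentiable in the momentum and independent on that set. The main step concerns a single torus: an invariant Lagrangian graph of a Tonelli Hamiltonian is $C^\infty$ whenever its dynamics is $C^1$ conjugate to a linear flow, or bi--Lipschitz conjugate to a nonresonant one. No Diophantine condition is required. If the frequency is Diophantine, a bi--Lipschitz conjugacy is itself $C^\infty$, so that the graph is a KAM torus.
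\end{abstract}
\maketitle

\section{Introduction}

According to the Liouville--Arnold theorem, a Hamiltonian with $N$ degrees of freedom and $N$ independent commuting first integrals admits action--angle variables around each compact level set. In the classical proof the angles are built from the flows of the integrals, so the coordinates it provides are no better than the integrals themselves.

Commutation keeps a meaning when those flows do not exist. Barles and Tourin \cite{BT} showed that convex Hamiltonians of class $C^1$ with zero Poisson bracket have commuting Lax--Oleinik semigroups, and Cardin and Viterbo \cite{CV} introduced a notion of commutation for continuous functions. Weak KAM Theory links these matters with dynamics. Commuting Tonelli Hamiltonians share their Aubry sets \cite{So,Za}, and Sorrentino \cite{So} and Butler and Sorrentino \cite{BS} used the invariance of these sets to produce invariant Lagrangian graphs from integrals of class $C^2$. Davini and Zavidovique \cite{DZ} then proved that continuous, strictly convex Hamiltonians with commuting semigroups still have the same weak KAM solutions and the same Aubry set.

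One is led to ask how much of integrability itself survives when the integrals are not regular. The closest answer we know of is due to Arnaud and Xue \cite{AX}. For a $C^1$ foliation by invariant Lagrangian tori, they show that the flow on each torus is $C^1$ conjugate to a linear one and that action--angle variables exist as a homeomorphism; see also \cite{AZ} for twist maps. We prove that, for a smooth and nondegenerate Hamiltonian, nothing is lost. Here and below, {\em smooth} means $C^\infty$.

\begin{teorema}\label{teo LA}
Let $H$ be a smooth function on a symplectic manifold of dimension $2N$. Let $G=(G_1,\dots,G_N)$ be a $C^1$ submersion such that $\{H,G_i\}=\{G_i,G_j\}=0$, and let $\Lambda$ be a compact connected component of a level set of $G$. Near $\Lambda$ the level sets are tori, parametrized by their actions $c\in\R^N$, and $H=\alpha(c)$ with $\alpha$ of class $C^2$.

If $D^2\alpha$ is invertible at $\Lambda$, there are a ball $\Omega\subset\R^N$ and a smooth symplectic diffeomorphism $\Psi$ from $\T^N\times\Omega$ onto a neighborhood of $\Lambda$ such that $H\circ\Psi$ and $G\circ\Psi$ only depend on the second variable.
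\end{teorema}

In other words, the integrals can only be rough by being rough functions of smooth ones. The nondegeneracy assumption cannot be removed, see Remark \ref{oss sharp}. In the setting of weak KAM Theory it is automatic, and so are the involution of the integrals and the existence of the torus.

\begin{teorema}\label{teo Aubry}
Let $H$ be a smooth Tonelli Hamiltonian on $\T^N\times\R^N$ and let $\A_{c_0}$ be its Aubry set of class $c_0$. Assume that one of the following holds:
\begin{itemize}
\item[{\em (a)}] $G_1,\dots,G_N$ are $C^1$ first integrals of $H$, defined near $\A_{c_0}$, whose differentials are independent at each point of $\A_{c_0}$;
\item[{\em (b)}] $G_1,\dots,G_N$ are continuous convex Hamiltonians, differentiable in $p$, whose Lax--Oleinik semigroups commute with that of $H$, and the vectors $D_pG_i$ are independent at each point of $\A_{c_0}$.
\end{itemize}
Then, for $c$ near $c_0$, the equation $H(x,c+Du)=\alpha(c)$ has a unique viscosity solution $u_c$ on $\T^N$ with $u_c(0)=0$, and $u_c(x)$ is smooth in $(x,c)$. The graphs of $c+Du_c$ are the tori of a system of smooth action--angle variables, and each $G_i$ is constant on them.
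\end{teorema}

Both results rest on a regularity theorem for a single torus, in which no first integral appears.

\begin{teorema}\label{teo torus}
Let $H$ be a smooth Tonelli Hamiltonian on $\T^N\times\R^N$, let $u\in C^1(\T^N)$ solve $H(x,c+Du)=\alpha(c)$, and let $\phi^t$ be the flow of $D_pH(x,c+Du)$. Assume that $\Theta\circ\phi^t=\Theta+t\omega$ for some homeomorphism $\Theta$ of $\T^N$ and some $\omega\in\R^N$.
\begin{itemize}
\item[{\em (i)}] If $\Theta$ is a $C^1$ diffeomorphism, or if $\Theta$ is bi--Lipschitz and $\omega$ is nonresonant, then $u$ is smooth.
\item[{\em (ii)}] If $\Theta$ is bi--Lipschitz and $\omega$ is Diophantine, then $\Theta$ is a smooth diffeomorphism.
\end{itemize}
\end{teorema}

Under the hypotheses of {\em (i)}, Arnaud \cite{Ar} proved that the graph of $Du$ is of class $C^1$. Statements like {\em (ii)} belong to KAM Theory, see Salamon and Zehnder \cite{SZ}, Gonz\'alez--Enr\'{\i}quez and de la Llave \cite{GL}, and, for invariant curves, Katznelson and Ornstein \cite{KO}. In \cite{SZ,GL} the conjugacy must have a number of derivatives that grows with the Diophantine exponent, hence with the dimension. Here the threshold is Lipschitz in every dimension, and the smoothness of the torus involves no small divisors at all. Some hypothesis on $\Theta$ beyond continuity is to be expected, in view of the critical golden tori constructed by Koch \cite{Ko}.

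The proof of Theorem \ref{teo torus} is an induction on scales. We look at the time $T$ map in boxes of length $\delta$ and height $\delta/T$ along the torus. This rescaling comes from the renormalization approach to invariant circles \cite{Mac}, but $T$ is not a return time and the boxes are centered on a curved approximation of the torus. Two observations feed each other. By the twist, the momentum is a smooth function of the initial and final positions; since the dynamics is almost affine at small scales, the torus is much closer to a smooth graph than the height of the boxes. Once this is known, the map can be iterated many times while shrinking $\delta$ very little.

To pass from the leaves to the foliation we use periodic tori, following Lochak's idea of simultaneous approximation \cite{Lo}. Such a torus carries a flat metric, as was found in the convex case in \cite{AABZ}, and Poincar\'e's classical argument on periodic orbits removes all the obstructions to a formal solution around it. The estimates behind Theorem \ref{teo torus} make these formal solutions accurate on neighborhoods large enough to cover all the frequencies.

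It follows that a Finsler torus whose geodesic flow is $C^1$ conjugate to that of a flat one is smoothly so, see Corollary \ref{cor global}. This bears on the problem of the smoothness of the Heber foliation \cite{CK,BC}. We do not address the question, raised in \cite{AABZ}, of whether a continuous invariant foliation must be $C^1$; for planar billiards near the boundary, see \cite{OA}. Nor do we treat integrals that are only Lipschitz.\medskip

Section \ref{sez prel} collects notation and known facts. Section \ref{sez graph} contains the induction on scales and the proof of Theorem \ref{teo torus}. Theorems \ref{teo LA} and \ref{teo Aubry} are proved in Sections \ref{sez LA} and \ref{sez Aubry}. Two auxiliary lemmas are deferred to Appendix \ref{app lemmas}, and Appendix \ref{app commutation} shows that commutation of semigroups yields first integrals.

\section{Preliminaries}\label{sez prel}

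\subsection{Notation and conventions}
We set $\T^N=\R^N/\Z^N$ and use the same symbol for a map on $\T^N$, or on $\T^N\times\R^N$, and for its lift. The closed ball of center $x$ and radius $r$ is $B(x,r)$, and $A^{-\top}$ is the inverse of the transpose of a matrix $A$. A {\em modulus} is an increasing function $\eps:(0,+\infty)\to(0,+\infty)$ tending to $0$ at $0$. We fix a nonnegative mollifier $\rho_r$ supported in $B(0,r)$.

A {\em closed form of class $c$} is a continuous map $P=c+Du$ with $u\in C^1(\T^N)$; thus $c$ is the mean of $P$. A vector $\omega$ is {\em nonresonant} if $\langle k,\omega\rangle\neq0$ for all $k\in\Z^N\setminus\{0\}$, and {\em Diophantine} if $|\langle k,\omega\rangle|\geqslant\gamma|k|^{-\tau}$ for all such $k$ and some $\gamma,\tau>0$.

As in \cite{DZ}, a {\em convex Hamiltonian} is a continuous function on $\T^N\times\R^N$ that is convex and uniformly superlinear in $p$. A {\em smooth Tonelli Hamiltonian} is a smooth convex Hamiltonian with $D^2_pH$ positive definite. The Hamiltonian vector field of $H$ is $X_H=(D_pH,-D_xH)$, and its flow is $\Phi^t_H=(x_t,p_t)$.

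\subsection{Invariant graphs}
Let $H$ be smooth with a complete flow, and let $P$ be a Lipschitz closed form whose graph is invariant. The induced flow $\phi^t(x)=x_t(x,P(x))$ is generated by the Lipschitz vector field $V=D_pH(\cdot,P)$. We need the following classical formula.

\begin{lemma}\label{lemma twist}
At each point $x$ where $DP$ exists and is symmetric,
\begin{equation}\label{eq twist}
D_px_t\big(x,P(x)\big)=D\phi^t(x)\int_0^t D\phi^s(x)^{-1}\,D_p^2H\big(\Phi_H^s(x,P(x))\big)\,D\phi^s(x)^{-\top}\dd s .
\end{equation}
\end{lemma}

\begin{proof}
Let $(Y,Z)$ be the matrix solution of the linearized Hamilton equations with initial value $(I,DP(x))$. Then $Y(t)=D\phi^t(x)$ is invertible and $S=ZY^{-1}$ is symmetric. Let $(y,q)$ be a solution with $y(0)=0$. The linearized flow is symplectic, so $Y^\top(q-Sy)=q(0)$ for all times. Hence $\dot y=\dot YY^{-1}y+D^2_pH\,Y^{-\top}q(0)$, and \eqref{eq twist} follows by variation of constants.
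\end{proof}

\subsection{Facts from weak KAM Theory}
Let $H$ be a smooth Tonelli Hamiltonian. We denote by $\alpha(c)$ the only constant for which $H(x,c+Du)=\alpha(c)$ has viscosity solutions on $\T^N$. The function $\alpha$ is superlinear. The following facts can be found in \cite{Fa}, except for the existence of $v$ in (K2), which is proved in \cite{Be}.

\begin{itemize}
\item[(K1)] A solution $u$ of class $C^1$ is of class $C^{1,1}$, and the graph of $c+Du$ is invariant.
\item[(K2)] The Aubry set $\A_c\subset\T^N\times\R^N$ is nonempty, compact and invariant. There is $v\in C^{1,1}(\T^N)$ with $H(x,c+Dv)\leqslant\alpha(c)$ and
\[
\A_c=\big\{\big(x,c+Dv(x)\big)\,:\,H\big(x,c+Dv(x)\big)=\alpha(c)\big\}.
\]
\item[(K3)] If $\A_c$ projects onto $\T^N$, then $v$ is the only viscosity solution, up to constants. Moreover, every neighborhood of $\A_c$ contains $\A_{c'}$ for $c'$ close to $c$. (Indeed $\A_c$ then coincides with the Ma\~n\'e set, which is upper semicontinuous in $c$.)
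\end{itemize}

\section{Regularity properties of invariant graphs}\label{sez graph}

We first work in discrete time and without convexity. Let $\Phi$ be a smooth symplectic diffeomorphism of $\T^N\times\R^N$ and let $P$ be a closed form whose graph is $\Phi$--invariant. We denote by $\phi$ the induced homeomorphism of the base, by $x_n$ the first component of $\Phi^n$, and we set
\[
Q_n(x):=\frac1n\,D_px_n\big(x,P(x)\big).
\]
We assume that there are a constant $L\geqslant1$ and a modulus $\eps$ such that:
\begin{itemize}
\item[(A1)] $|P|\leqslant L$, and the maps $P$ and $\phi^n$, $n\in\Z$, are $L$--Lipschitz;
\item[(A2)] $\|Q_n\|\leqslant L$ and $\|Q_n^{-1}\|\leqslant L$ everywhere, for every $n\geqslant1$;
\item[(A3)] for every $n\geqslant 1$, $x\in\R^N$ and $r>0$ there is a matrix $A$ such that
\[
|\phi^n(y)-\phi^n(x)-A(y-x)|\leqslant r\,\eps(r)\qquad\hbox{for all $y\in B(x,r)$.}
\]
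\end{itemize}

\begin{prop}\label{prop core}
Under assumptions {\rm (A1)--(A3)} the form $P$ is smooth. For every $j\geqslant1$ and $\eta>0$,
\[
\|P\|_{C^j}\leqslant C_j\qquad\hbox{and}\qquad\|D\phi^n\|_{C^j}\leqslant C_{j,\eta}\,n^\eta\quad\hbox{for all $n\geqslant1$},
\]
where the constants depend on $P$ only through $L$ and $\eps$.
\end{prop}

We fix an integer $k\geqslant4$. A {\em frame} is a triple $(T,\delta,a)$, where $T\geqslant 1$ is an integer, $\delta\in(0,1]$ and $a$ is a smooth closed form. It defines coordinates $(X,Y)$ on $\R^N\times\R^N$ by
\[
x=\delta X,\qquad p=a(\delta X)+\frac{\delta}{T}\,Y .
\]
In these coordinates $\Phi^T$ becomes a map $F=(F_1,F_2)$. It is symplectic, because the change of variables multiplies the symplectic form by a constant. The form $P$ and the map $\phi^T$ become
\[
W(X)=\frac T\delta\,(P-a)(\delta X),\qquad f(X)=\frac1\delta\,\phi^T(\delta X),
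\]
and we have
\begin{equation}\label{eq frame}
F\big(X,W(X)\big)=\big(f(X),W(f(X))\big),\qquad D_YF_1\big(X,W(X)\big)=Q_T(\delta X).
\end{equation}
All the iterates of $f$ and $f^{-1}$ are $L$--Lipschitz. By (A3), for each $X_0$ there is a matrix $A(X_0)$ with
\begin{equation}\label{eq affine}
|f(X)-f(X_0)-A(X_0)(X-X_0)|\leqslant 2\eps(2\delta)\qquad\hbox{on $B(X_0,2)$.}
\end{equation}

\begin{definition}
A frame is {\em $K$--regular} if $|W|\leqslant1/4$ on $\R^N$ and $\|D^lF\|\leqslant K$ on $\{|Y|\leqslant1\}$ for $1\leqslant l\leqslant k$.
\end{definition}

\begin{lemma}\label{lemma start}
There is $K_0=K_0(\Phi,L,k)$ such that, for every $\delta\in(0,1]$, some frame $(1,\delta,a)$ is $K_0$--regular.
\end{lemma}

\begin{proof}
Take $a=P*\rho_{\delta/4L}$. Then $|P-a|\leqslant\delta/4$, and $b(X)=\delta^{-1}a(\delta X)$ has derivatives of orders $1,\dots,k$ bounded independently of $\delta$. The same is true of $\delta^{-1}\Phi(\delta\,\cdot)$ in the region corresponding to $|p|\leqslant L+1$. The map $F$ is the conjugate of the latter by $(X,Y)\mapsto(X,Y+b(X))$.
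\end{proof}

From now on $K:=\max\{K_0,8L^3\}$. In the next two lemmas, $C$ stands for constants depending only on $K$, $L$, $k$ and $N$. The symbol $o(1)$ stands for quantities that tend to $0$ with $\delta$, uniformly with respect to $T$, $a$ and the base point.

The first lemma uses the twist to improve the approximation of $P$.

\begin{lemma}\label{lemma improve}
Let $(T,\delta,a)$ be $K$--regular, with $\delta$ small. There is a smooth closed form $a'$ such that
\begin{equation}\label{eq increment}
\|D^l(a'-a)\|_\infty\leqslant C\,\delta^{1-l}/T\qquad\hbox{for $0\leqslant l\leqslant k$,}
\end{equation}
and such that, in the frame $(T,\delta,a')$, one has $\|W\|_\infty=o(1)$ and $\|D^lF\|\leqslant C$ on $\{|Y|\leqslant1/2\}$ for $1\leqslant l\leqslant k$.
\end{lemma}

\begin{proof}
We work in the frame $(T,\delta,a)$. Differentiating $F_1(X,W(X))=f(X)$ and using (A2), we find that $W$ is $L(L+K)$--Lipschitz.

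Fix $X_0$. By \eqref{eq frame} and (A2), the inverse function theorem applies to $(X,Y)\mapsto(X,F_1(X,Y))$ at $(X_0,W(X_0))$ with uniform constants. Write the local inverse as $(X,X')\mapsto(X,Z(X,X'))$, so that $\|Z\|_{C^k}\leqslant C$. Since $W$ is uniformly Lipschitz, $W(X)=Z(X,f(X))$ on a ball $B(X_0,1/C)$. On a ball of this kind, the function
\[
W^*(X):=Z\big(X,\,f(X_0)+A(X_0)(X-X_0)\big)
\]
satisfies $\|W^*\|_{C^k}\leqslant C$ and, by \eqref{eq affine}, $|W-W^*|\leqslant C\eps(2\delta)$.

Let $r=\eps(2\delta)^{1/k}$ and $W_r=W*\rho_r$. Writing $W=W^*+(W-W^*)$ near $X_0$, we get
\[
\|D^lW_r(X_0)\|\leqslant C+C\eps(2\delta)\,r^{-l}\leqslant C\qquad\hbox{for $l\leqslant k$.}
\]
Moreover $|W_r|\leqslant1/4$ and $|W-W_r|\leqslant Cr$. Set $a'=a+\delta T^{-1}W_r(\cdot/\delta)$. This form is periodic and closed, as $a'-a$ is a mollification of $P-a$. Passing from $a$ to $a'$ replaces $W$ by $W-W_r$ and conjugates $F$ by $(X,Y)\mapsto(X,Y+W_r(X))$. The assertions follow.
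\end{proof}

The second lemma multiplies the time by a large factor $m$, at the price of dividing $\delta$ by a small power of $m$ when $k$ is large.

\begin{lemma}\label{lemma iterate}
There are an integer $m\geqslant4$ and $\delta_0>0$ with the following property. Set $\lambda=m^{3/(k-2)}$. If $(T,\delta,a)$ is $K$--regular and $\delta\leqslant\delta_0$, then $(mT,\delta/\lambda,a')$ is $K$--regular.
\end{lemma}

\begin{proof}
We work in the frame $(T,\delta,a')$. We will choose $m$ first and $\delta_0$ afterwards, so the terms $o(1)$ may depend on $m$, while the constants $C$ do not.\smallskip

{\bf Step 1: the linear parts.} Fix $X_0$ and set $X_i=f^i(X_0)$, $A_i=A(X_i)$. Each $f^s$ maps $B(X_i,1/L)$ into $B(X_{i+s},1)$. Hence, for $0\leqslant i<j\leqslant m$, repeated use of \eqref{eq affine} gives
\[
f^{j-i}(X)=X_j+A_{j-1}\cdots A_i\,(X-X_i)+o(1)\qquad\hbox{on $B(X_i,1/L)$.}
\]
As $f^{j-i}$ and its inverse are $L$--Lipschitz, for small $\delta$ we have
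\begin{equation}\label{eq products}
\big\|(A_{j-1}\cdots A_i)^{\pm1}\big\|\leqslant2L .
\end{equation}
Since $W=o(1)$, relations \eqref{eq frame} and \eqref{eq affine} yield, on $B(X_i,2)$,
\begin{equation}\label{eq zero section}
F_1(X,0)=X_{i+1}+A_i(X-X_i)+o(1),\qquad F_2(X,0)=o(1).
\end{equation}
The remainders are bounded in $C^k$, so they are $o(1)$ in $C^{k-1}$ by interpolation. The map $F$ being symplectic, $(D_XF_1)^\top D_YF_2-(D_XF_2)^\top D_YF_1=I$. Therefore
\begin{equation}\label{eq normal}
D_YF_2(X,0)=A_i^{-\top}+o(1)
\end{equation}
uniformly on $B(X_i,2)$, and then in $C^{k-2}$, by interpolation again.\smallskip

{\bf Step 2: stretching the fibers.} On $E_i:=B(X_i,2)\times B(0,2)$ we consider
\[
\widehat F(X,Y):=\big(F_1(X,Y/m),\,m\,F_2(X,Y/m)\big).
\]
Expand $F_1$ and $F_2$ at $Y=0$, to orders zero and one respectively, with integral remainders. By \eqref{eq zero section} and \eqref{eq normal}, for small $\delta$,
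\begin{equation}\label{eq near affine}
\big\|\widehat F-\big(X_{i+1}+A_i(X-X_i),\,A_i^{-\top}Y\big)\big\|_{C^{k-2}(E_i)}\leqslant C/m .
\end{equation}
For the two remaining orders we only use the obvious bound $\|D^l\widehat F\|\leqslant Cm$.

By \eqref{eq products} and \eqref{eq near affine}, any product of differentials of $\widehat F$, taken at points of $E_i,E_{i+1},\dots,E_{j-1}$ in this order, has norm at most $2L(1+2LC/m)^m$. This is bounded independently of $m$. The points $z_i=(X_i,mW(X_i))=(X_i,o(1))$ form an orbit of $\widehat F$. By induction on $i\leqslant m$ we infer that
\[
\widehat F^i\big(B(z_0,2/\lambda)\big)\subset B(z_i,C/\lambda)\subset E_i
\]
if $m$ is large. Lemma \ref{lemma chain} now gives, on $B(z_0,2/\lambda)$,
\begin{equation}\label{eq iterates}
\|D^l\widehat F^m\|\leqslant C\quad\hbox{for $1\leqslant l\leqslant k-2$,}\qquad
\|D^l\widehat F^m\|\leqslant Cm^2\quad\hbox{for $l=k-1,\,k$.}
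\end{equation}

{\bf Step 3: the new frame.} In the frame $(mT,\delta/\lambda,a')$, the map $\Phi^{mT}$ is $F'=\lambda\widehat F^m(\cdot/\lambda)$, and $P$ is $\lambda m\,W(\cdot/\lambda)=o(1)$. If $|Y|\leqslant1$, then $(X_0,Y/\lambda)\in B(z_0,2/\lambda)$, and $X_0$ was arbitrary. So \eqref{eq iterates} shows that, on $\{|Y|\leqslant1\}$,
\[
\|D^lF'\|\leqslant \max\big\{C\lambda^{-1},\,Cm^2\lambda^{2-k}\big\}=\max\{C/\lambda,\,C/m\}\leqslant1
\]
for $2\leqslant l\leqslant k$ and $m$ large. For $l=1$ we need a bound that does not involve $K$. By \eqref{eq frame}, \eqref{eq zero section} and \eqref{eq normal},
\[
D\widehat F(z_i)=\begin{pmatrix}A_i&Q_T(\delta X_i)/m\\0&A_i^{-\top}\end{pmatrix}+o(1).
\]
Multiplying these $m$ matrices and using \eqref{eq products} and (A2), we get $\|D\widehat F^m(z_0)\|\leqslant2L+4L^3+o(1)$. By \eqref{eq iterates} with $l=2$, we conclude that $\|DF'\|\leqslant 7L^3+C/\lambda\leqslant K$.
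\end{proof}

\begin{proof}[Proof of Proposition \ref{prop core}]
Fix $j\geqslant2$ and take any $k\geqslant3j$, so that $\lambda^{j-1}<m$. Lemmas \ref{lemma start} and \ref{lemma iterate} provide $K$--regular frames $(m^i,\delta_i,a_i)$, $i\geqslant 0$, with $\delta_i=\delta_0\lambda^{-i}$. The forms $a_i$ converge uniformly to $P$. By \eqref{eq increment}, for $l\leqslant j$ the norms $\|D^l(a_{i+1}-a_i)\|_\infty$ are dominated by the decreasing geometric sequence $C\delta_i^{1-l}m^{-i}$. Hence $P\in C^j$ with a uniform bound. Allowing from now on $C$ to depend on $m$ and $\delta_0$, we also have
\[
\|D^l(P-a_i)\|_\infty\leqslant C\,\delta_i^{1-l}m^{-i}\qquad\hbox{for $l\leqslant j$.}
\]
This means that $\|W\|_{C^j}\leqslant C$ in each frame. As $f=F_1(\cdot,W)$, we deduce $\|D^l\phi^{m^i}\|\leqslant C\delta_i^{1-l}$ for $1\leqslant l\leqslant j$.

Let $m^{s-1}\leqslant n<m^s$. Expanding $n$ in base $m$, we write $\phi^n$ as a composition of at most $ms$ maps $\phi^{m^i}$ with $i<s$. In the variable $X=ms\,x/\delta_s$, their derivatives of orders $2,\dots,j$ are at most $C/(ms)$. By (A1) and Lemma \ref{lemma chain},
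\[
\|D^l\phi^n\|\leqslant C\,(ms/\delta_s)^{l-1}\leqslant C\big((1+\log n)\,n^{3/(k-2)}\big)^{j-1}\qquad\hbox{for $1\leqslant l\leqslant j$.}
\]
Since $j$, and then $k$, can be taken arbitrarily large, the proof is complete.
\end{proof}

We return to flows. When the dynamics is minimal, (A3) follows from the other two assumptions. The first part of the argument recovers a result of \cite{Ar}; the second one is in the spirit of the Gottschalk--Hedlund theorem.

\begin{lemma}\label{lemma minimal}
Let $\Phi=\Phi^1_H$, and let the graph of $P$ be invariant by the flow of $H$. Assume {\rm (A1)} and {\rm (A2)}. If the flow $\phi^t$ is minimal, then {\rm (A3)} holds for some modulus.
\end{lemma}

\begin{proof}
Almost everywhere we have $D\phi^n=D_xx_n+nQ_n\,DP$. Thus $DP$ is within $L^2/n$ of the continuous function $-(nQ_n)^{-1}D_xx_n(\cdot,P)$. Letting $n\to\infty$, we see that $P$, and hence each $\phi^t$, is of class $C^1$.

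The maps $\phi^t$, $t\in\R$, are equi--Lipschitz. So the norms $\|v\|_x:=\sup_{t}|D\phi^t(x)v|$ are uniformly equivalent to the Euclidean one. They are preserved by the flow and lower semicontinuous in $x$. Set
\[
d(x):=\limsup_{y\to x}\ \sup_{v\neq0}\,\Big|\log\frac{\|v\|_y}{\|v\|_x}\Big| .
\]
By Baire's theorem, there is a point $x_0$ where $x\mapsto\|v\|_x$ is continuous for all rational $v$. Then $d(x_0)=0$, and $d(x)\to0$ as $x\to x_0$ by the triangle inequality. But $d$ is constant on orbits, since each $D\phi^t$ is continuous. By minimality $d\equiv0$, that is, $\|\cdot\|_x$ depends continuously on $x$.

Suppose that (A3) fails. Then there are $n_i$, $y_i$ and $r_i\to0$ such that the maps $f_i(z)=r_i^{-1}\big(\phi^{n_i}(y_i+r_iz)-\phi^{n_i}(y_i)\big)$ stay away from all linear maps, uniformly on $B(0,1)$. Along a subsequence, $y_i\to y$ and $\phi^{n_i}(y_i)\to y'$ in $\T^N$, and $f_i^{\pm1}$ converge locally uniformly. The limit of $f_i$ is a surjective isometry from $(\R^N,\|\cdot\|_y)$ to $(\R^N,\|\cdot\|_{y'})$ fixing $0$. It is linear by the Mazur--Ulam theorem, a contradiction.
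\end{proof}

\begin{proof}[Proof of Theorem \ref{teo torus}]
{\em (i)} Let $P=c+Du$ and $\Phi=\Phi_H^1$. As $\phi^t=\Theta^{-1}(\Theta+t\omega)$, condition (A1) follows from (K1). The integrand in \eqref{eq twist} is then symmetric and lies between two fixed positive multiples of $I$. This gives (A2) almost everywhere, hence everywhere by continuity. If $\Theta$ is a $C^1$ diffeomorphism, the maps $D\phi^t$ are equicontinuous, which implies (A3). In the other case (A3) comes from Lemma \ref{lemma minimal}. We conclude by Proposition \ref{prop core}.\smallskip

{\em (ii)} Composing $\Theta$ with an affine automorphism of $\T^N$, which keeps $\omega$ Diophantine, we may assume that $\Theta^{-1}=\id+v$ with $v$ periodic, Lipschitz and of zero mean. As in Herman's work \cite{He}, we consider the averages
\[
\Theta_T:=\frac1T\int_0^T(\phi^t-t\omega)\dd t=\Theta+\frac1T\int_0^Tv(\Theta+t\omega)\dd t .
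\]
By Fourier series, $v*\rho_r=Dw\,\omega$ for a periodic $w$ with $|w|\leqslant Cr^{-\tau-N-1}$. Hence $|\Theta_T-\Theta|\leqslant Cr+CT^{-1}r^{-\tau-N-1}$ for all $r\in(0,1]$, and so $|\Theta_T-\Theta|\leqslant CT^{-\sigma}$ for $T\geqslant1$, with $\sigma=1/(\tau+N+2)$. On the other hand, Proposition \ref{prop core} gives $\|\Theta_T-\id\|_{C^{2j}}\leqslant C_jT^{\sigma/2}$. By interpolation, $\|\Theta_{2T}-\Theta_T\|_{C^j}\leqslant C_jT^{-\sigma/4}$. Summing over $T=2^i$, we find that $\Theta$ is smooth. Being bi--Lipschitz, it is a diffeomorphism.
\end{proof}

\begin{oss}
The choice $H=\frac12|p|^2+\langle V(x),p\rangle$, $c=0$, $u=0$ shows that a bi--Lipschitz conjugacy between a smooth flow on $\T^N$ and a Diophantine linear flow is always smooth.

The proof of Theorem \ref{teo torus} also applies to an essential invariant circle of a smooth area--preserving twist map. Such a circle is a Lipschitz graph by Birkhoff's theorem, and \eqref{eq twist} is replaced by
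\[
D_px_n=(\phi^n)'\,\sum_{i=0}^{n-1}\frac{(D_px_1)\circ\Phi^i}{(\phi^i)'\,(\phi^{i+1})'}.
\]
\end{oss}

\begin{oss}\label{oss sharp}
Without twist, Theorems \ref{teo LA} and \ref{teo torus}--{\em (i)} fail. Take a nonresonant $\omega\in\R^2$ and $k_n\in\Z^2$ with $|k_{n+1}|\geqslant2|k_n|>0$ and $|\langle k_n,\omega\rangle|\leqslant|k_n|^{-n}$. The function $v=\sum_n|k_n|^{-3}\cos(2\pi\langle k_n,x\rangle)$ is $C^2$ and not smooth, while $H=\langle\omega,p-Dv(x)\rangle$ is smooth. The components of $p-Dv(x)$ are commuting $C^1$ integrals of $H$, and the dynamics on their level sets is linear, but none of these sets is smooth.
\end{oss}

\section{Nonregular first integrals and action--angle variables}\label{sez LA}

In this section $H$ is a smooth function on $\T^N\times\R^N$ with a complete flow, not necessarily convex. We are given an open set $\Omega\subset\R^N$ and a map $P:\T^N\times\Omega\to\R^N$ such that:
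\begin{itemize}
\item[(F)] $P$ is of class $C^1$ and $D_cP$ is everywhere invertible; each $P_c=P(\cdot,c)$ is a closed form of class $c$, and $H(\cdot,P_c)$ is a constant $\alpha(c)$.
\end{itemize}

\begin{prop}\label{prop family}
Under assumption {\rm (F)}, the function $\alpha$ is of class $C^2$. If $D^2\alpha(c_0)$ is invertible, then $P$ is smooth near $\T^N\times\{c_0\}$.
\end{prop}

The graph of $P_c$ is Lagrangian and lies in an energy level, so it is invariant. We denote by $V_c$ and $\phi^t_c$ the induced vector field and flow. Let $S(\cdot,c)$ be the primitive of $P_c$ on $\R^N$ that vanishes at $0$, and set
\[
\Theta_c:=D_cS(\cdot,c),\qquad\omega(c):=D\alpha(c),\qquad g_c:=D\Theta_c\;D_p^2H(\cdot,P_c)\;D\Theta_c^\top .
\]
The map $\Theta_c-\id$ is periodic and $D\Theta_c=(D_cP)^\top$. So $\Theta_c$ is a $C^1$ diffeomorphism of $\T^N$, depending continuously on $c$ in the $C^1$ topology. Differentiating $H(x,P)=\alpha(c)$ in $c$, we get $D\Theta_c\,V_c=\omega(c)$, that is,
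\begin{equation}\label{eq conj}
\Theta_c\circ\phi_c^t=\Theta_c+t\,\omega(c).
\end{equation}

\begin{lemma}\label{lemma Hessian}
The function $\alpha$ is of class $C^2$, and $D^2\alpha(c)=\int g_c\dd\mu$ for every $\phi_c^t$--invariant probability measure $\mu$.
\end{lemma}

\begin{proof}
By \eqref{eq conj}, $\int V_c\dd\mu=\omega(c)$. By invariance, $\int\langle V_c,Dw\rangle\dd\mu=0$ for every $w\in C^1(\T^N)$. Hence $\int\langle V_c,P_{c+h}-P_c\rangle\dd\mu=\langle\omega(c),h\rangle$. Expanding $H(x,P_{c+h})$ at $P_c$ and integrating, we find
\[
\alpha(c+h)=\alpha(c)+\langle\omega(c),h\rangle+\frac12\int\langle g_ch,h\rangle\dd\mu+o(|h|^2),
\]
locally uniformly in $c$. So $\int g_c\dd\mu$ does not depend on $\mu$. The choice $\mu=|\det D\Theta_c|\dd x$ shows that it is continuous in $c$, and we conclude by the converse of Taylor's theorem.
\end{proof}

Assume now that $D^2\alpha(c_0)$ is invertible. We restrict $c$ to a closed ball $\Omega_0$ centered at $c_0$ on which $\omega$ is a bi--Lipschitz diffeomorphism. All constants below are uniform on $\Omega_0$.

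\begin{lemma}\label{lemma leaves}
For every $j\geqslant1$, $\eta>0$ and $t\geqslant0$, we have $\|P_c\|_{C^j}\leqslant C_j$ and $\|D\phi_c^t\|_{C^j}\leqslant C_{j,\eta}(1+t)^\eta$.
\end{lemma}

\begin{proof}
By \eqref{eq conj}, the maps $D\phi^t_c$ are uniformly bounded and equicontinuous, and \eqref{eq twist} reads
\[
D_px_t\big(x,P_c(x)\big)=D\Theta_c(\phi^t_cx)^{-1}\Big(\int_0^tg_c(\phi^s_cx)\dd s\Big)D\Theta_c(x)^{-\top}.
\]
The averages $t^{-1}\int_0^tg_c(\phi_c^sx)\dd s$ converge to $D^2\alpha(c)$ uniformly in $(x,c)$. Otherwise, a limit of measures equidistributed on long pieces of orbits would contradict Lemma \ref{lemma Hessian}. So (A1)--(A3) hold for $\Phi=\Phi_H^{t_0}$ with $t_0$ large, with $L$ and $\eps$ independent of $c$. We apply Proposition \ref{prop core}.
\end{proof}

It remains to prove regularity across the leaves. We call $(c_1,T)$ a {\em periodic pair} if $c_1$ is interior to $\Omega_0$, $T\geqslant1$ is an integer and $T\omega(c_1)\in\Z^N$. Given such a pair, we abbreviate
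\[
\Theta=\Theta_{c_1},\qquad\omega_1=\omega(c_1),\qquad Q=D^2\alpha(c_1).
\]
A smooth function attached to the pair is said to be $\OO(T^s)$ if, for all $j$ and $\eta>0$, its $C^j$ norm is at most $C_{j,\eta}T^{s+\eta}$, with constants independent of the pair.

\begin{lemma}\label{lemma flat}
For each periodic pair, $\Theta$ is smooth, and $D\Theta$ and $D(\Theta^{-1})$ are $\OO(1)$.
\end{lemma}

\begin{proof}
By Lemma \ref{lemma Hessian}, the mean of $g_{c_1}$ over any orbit is $Q$. In view of \eqref{eq conj}, this can be written as
\[
(D\Theta)^{-1}Q\,(D\Theta)^{-\top}=\frac1T\int_0^T(D\phi_{c_1}^s)^{-1}\,\big(D_p^2H(\cdot,P_{c_1})\circ\phi^s_{c_1}\big)\,(D\phi_{c_1}^s)^{-\top}\dd s .
\]
The right--hand side is $\OO(1)$ by Lemma \ref{lemma leaves}, and the left--hand side has a uniformly bounded inverse. Therefore
\begin{equation}\label{eq metric}
M:=D\Theta^\top Q^{-1}D\Theta
\end{equation}
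is a smooth, possibly indefinite, metric, and both $M$ and $M^{-1}$ are $\OO(1)$.

Let us check that $\Theta\in W^{2,2}_{loc}$. Fix $x_0$, let $\Delta$ be a difference quotient with a small increment, and set $v=D\Theta(x_0)^\top Q^{-1}\Delta\Theta$. This map is bounded independently of the increment. Applying $\Delta$ to \eqref{eq metric} and using the continuity of $D\Theta$, we obtain $|Dv+Dv^\top|\leqslant C+\frac12|Dv|$ near $x_0$, in the Hilbert--Schmidt norm. Korn's inequality $\|Dw\|_{L^2}\leqslant\|Dw+Dw^\top\|_{L^2}$, applied to $w=\chi v$ with a cut--off function $\chi$, then bounds $\|\chi Dv\|_{L^2}$ independently of the increment.

We may thus differentiate \eqref{eq metric}. The usual computation gives $\partial_i\partial_j\Theta=\sum_l\Gamma^l_{ij}\,\partial_l\Theta$, where the Christoffel symbols $\Gamma_{ij}^l$ of $M$ are $\OO(1)$. Since $(D\Theta)^{\pm1}$ are uniformly bounded, the assertion follows by induction on the order of the derivatives.
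\end{proof}

We introduce the symplectic coordinates $(\theta,q)$ given by $\theta=\Theta(x)$ and $p=P_{c_1}(x)+D\Theta(x)^\top q$. In these coordinates $H-\alpha(c_1)$ takes the form
\[
\HH(\theta,q)=\langle\omega_1,q\rangle+\frac12\langle g(\theta)q,q\rangle+O(|q|^3),\qquad g=g_{c_1}\circ\Theta^{-1},
\]
and $\HH$ is $\OO(1)$ on $\{|q|\leqslant1\}$. For a function $R$ of $\theta\in\T^N$, we set
\[
[R](\theta):=\frac1T\int_0^TR(\theta+t\omega_1)\dd t,\qquad
\mathcal IR(\theta):=\frac1T\int_0^Tt\,\big(R-[R]\big)(\theta+t\omega_1)\dd t .
\]
Then $\langle\omega_1,D\,\mathcal IR\rangle=R-[R]$, and $\mathcal I$ sends $\OO(T^s)$ to $\OO(T^{s+1})$. By Lemma \ref{lemma Hessian}, $[g]=Q$.

\begin{lemma}\label{lemma formal}
For every $J\geqslant1$ and every periodic pair, there is a function
\[
U(\theta,\zeta)=\langle\zeta,\theta\rangle+\sum_{j=2}^Ju_j(\theta,\zeta)
\]
with the following properties. Each $u_j$ is a homogeneous polynomial of degree $j$ in $\zeta$, whose coefficients are periodic in $\theta$ and $\OO(T^{j-1})$. The Taylor polynomial of degree $J$ of $\HH(\theta,D_\theta U)$ at $\zeta=0$ does not depend on $\theta$.
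\end{lemma}

\begin{proof}
We argue by induction, the case $J=1$ being trivial. Let $J\geqslant2$ and let $U$ be the function found for $J-1$. Denote by $R$ the term of degree $J$ in the expansion of $\HH(\theta,D_\theta U)$. The linear part of $\HH$ does not contribute to $R$, so $R$ is $\OO(T^{J-2})$. If $[R]$ does not depend on $\theta$, the function $U-\mathcal IR$ has the required properties. This is the case for $J=2$, since $[g]=Q$.

Let $J\geqslant3$, and write $[R]=\sum_kR_k(\zeta)e^{2\pi i\langle k,\theta\rangle}$. Only indices with $\langle k,\omega_1\rangle=0$ occur.\smallskip

\noindent{\bf Claim.} If $k\neq0$, then $R_k$ vanishes on the hyperplane $\langle k,Q\zeta\rangle=0$.\smallskip

Granting the Claim, the function
\[
w(\theta,\zeta):=-\sum_{k\neq0}\frac{R_k(\zeta)}{2\pi i\langle k,Q\zeta\rangle}\,e^{2\pi i\langle k,\theta\rangle}
\]
is a real homogeneous polynomial of degree $J-1$ in $\zeta$. It is $\OO(T^{J-2})$, because $|Qk|$ is bounded from below. As $\langle\omega_1,D_\theta w\rangle=0$, replacing $U$ by $U+w$ does not change the terms of degree less than $J$ in $\HH(\theta,D_\theta U)$. As $2(J-1)>J$, it replaces $R$ by $R'=R+\langle g\zeta,D_\theta w\rangle$. Now $[R']=[R]+\langle Q\zeta,D_\theta w\rangle=R_0$, so $U+w-\mathcal IR'$ is the function we need.

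Let us prove the Claim. The pair is fixed, and the constants in this argument may depend on it. The generating function $U-\mathcal IR$ defines symplectic coordinates $(\vartheta,\zeta)$ near $q=0$, with $\vartheta=\theta+O(|\zeta|)$, in which
\[
\HH=h(\zeta)+[R](\vartheta,\zeta)+O(|\zeta|^{J+1}),\qquad
h(\zeta)=\langle\omega_1,\zeta\rangle+\tfrac12\langle Q\zeta,\zeta\rangle+O(|\zeta|^3).
\]
Fix $\nu\in\Z^N$ and $\theta_0\in\T^N$, and let $\sigma=1/(nT)$, where $n$ is a large integer. The leaf of frequency $\omega_1+\sigma\nu$ lies in a region where $\zeta=O(\sigma)$. By \eqref{eq conj}, all its orbits are closed, with period $1/\sigma$ and displacement $\omega_1/\sigma+\nu\in\Z^N$. Along the one that starts above $\theta_0$, we have
\[
\dot\zeta=-D_\theta[R](\vartheta,\zeta)+O(\sigma^{J+1}),\qquad\dot\vartheta=\omega_1+Q\zeta+O(\sigma^2).
\]
Since $J\geqslant3$, $\zeta$ varies by $O(\sigma^2)$ over a period. The value of the displacement then forces
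\[
\zeta(t)=\sigma Q^{-1}\nu+O(\sigma^2),\qquad\vartheta(t)=\theta_0+t\omega_1+t\sigma\nu+O(\sigma)\qquad\hbox{for $0\leqslant t\leqslant1/\sigma$.}
\]
The integral of $\dot\zeta$ over a period is zero. Dividing it by $\sigma^{J-1}$ and letting $n\to\infty$, we get
\[
\int_0^1D_\theta[R]\big(\theta_0+s\nu,\,Q^{-1}\nu\big)\dd s=0 .
\]
As $\theta_0$ is arbitrary, $R_k(Q^{-1}\nu)=0$ whenever $k\neq0$ and $\langle k,\nu\rangle=0$. The multiples of such integer vectors $\nu$ are dense in $k^\perp$, and the Claim follows by homogeneity.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop family}]
We will approximate $c\mapsto P_c$ by polynomials on small balls. Fix an integer $J>16N$. Let $c_*$ be close to $c_0$, let $r>0$ be small, and set $\sigma:=r^{J/(4N)}$. The constants below may depend on $J$, but not on $c_*$ or $r$.\smallskip

{\bf Step 1: choice of the polynomial.} By Dirichlet's theorem, there is an integer $1\leqslant T\leqslant r^{-1/2}$ such that $T\omega(c_*)$ is within $Cr^{1/(2N)}$ of $\Z^N$. This provides a periodic pair $(c_1,T)$ with
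\begin{equation}\label{eq Dirichlet}
T\,|c-c_1|\leqslant Cr^{1/(2N)}\qquad\hbox{for every $c\in B(c_*,2r)$.}
\end{equation}
Let $U$ be given by Lemma \ref{lemma formal} and let $\mathcal B=\{\zeta\,:\,T|\zeta|\leqslant r^{1/(3N)}\}$. Note that $T\,D_\theta U$ is a polynomial in $T\zeta$ with $\OO(1)$ coefficients, and that $T^\eta\leqslant r^{-\eta/2}$. Hence, for $r$ small, on $\T^N\times\mathcal B$ we have
\begin{gather}
\|D_\zeta D_\theta U-I\|\leqslant1/2,\label{eq U1}\\
\big|D_\theta\big(\HH(\theta,D_\theta U)\big)\big|\leqslant CT\,r^{(J+1)/(3N)}\leqslant\sigma .\label{eq U2}
\end{gather}
We set
\[
\Pi(x,\zeta):=P_{c_1}(x)+D\Theta(x)^\top D_\theta U\big(\Theta(x),\zeta\big).
\]
This is a polynomial of degree at most $J$ in $\zeta$, and $\Pi(\cdot,\zeta)$ is a closed form of class $c_1+\zeta$. On $\T^N\times\mathcal B$, the matrices $D_x\Pi$ and $(D_\zeta\Pi)^{\pm1}$ are bounded by $C$.\smallskip

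{\bf Step 2: an approximate integral.} Let $c\in B(c_*,2r)$. On the graph of $P_c$ we have $|q|\leqslant C|c-c_1|$. By \eqref{eq Dirichlet} and \eqref{eq U1}, the equation $P_c(x)=\Pi(x,\zeta(x))$ defines a $C^1$ map $\zeta:\T^N\to\mathcal B$, and $|D\zeta|\leqslant C$. Differentiate the relation $q=D_\theta U(\theta,\zeta)$ along an orbit of this graph. Hamilton's equations give
\[
(D_\zeta D_\theta U)\,\dot\zeta=-D_\theta\big(\HH(\theta,D_\theta U)\big),
\]
so $|\dot\zeta|\leqslant2\sigma$ by \eqref{eq U1} and \eqref{eq U2}. Thus $Z=\zeta\circ\Theta_c^{-1}$ satisfies
\begin{equation}\label{eq Z}
|DZ|\leqslant C,\qquad|DZ\,\omega(c)|\leqslant2\sigma .
\end{equation}

{\bf Step 3: the approximation.} We claim that
\begin{equation}\label{eq approx}
\|P_c-\Pi(\cdot,c-c_1)\|_{L^2(\T^N)}\leqslant C\sigma^{1/(4N)}\qquad\hbox{for every $c\in B(c_*,r)$.}
\end{equation}
Consider first a class $c\in B(c_*,2r)$ such that $|\langle k,\omega(c)\rangle|\geqslant\sigma^{1/2}$ for all $k\in\Z^N$ with $0<|k|\leqslant\sigma^{-1/(4N)}$. Let $\bar Z\in\mathcal B$ be the mean of $Z$. We use the second inequality in \eqref{eq Z} for these Fourier modes and the first one for the others. Parseval's identity gives $\|Z-\bar Z\|_{L^2}\leqslant C\sigma^{1/(4N)}$, whence
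\[
\|P_c-\Pi(\cdot,\bar Z)\|_{L^2}\leqslant C\sigma^{1/(4N)}.
\]
Comparing the means of these two forms, we get $|c-c_1-\bar Z|\leqslant C\sigma^{1/(4N)}$. This proves the inequality in \eqref{eq approx} for such a class.

The excluded frequencies lie in at most $C\sigma^{-1/4}$ slabs of width at most $2\sigma^{1/2}$. They cannot cover a ball of radius $C'\sigma^{1/4}$ if $C'$ is large. Since $\sigma^{1/4}=o(r)$, each $c\in B(c_*,r)$ is within $C\sigma^{1/4}$ of a class of the previous kind. As $P$ and $\Pi$ are uniformly Lipschitz in their second variable, \eqref{eq approx} follows.\smallskip

{\bf Step 4: conclusion.} Finite differences of order $J+1$ annihilate $\Pi$. So, for $c$ near $c_0$ and $h$ small, \eqref{eq approx} yields
\[
\Big\|\sum_{i=0}^{J+1}(-1)^i\binom{J+1}{i}P_{c+ih}\Big\|_{L^2(\T^N)}\leqslant C\,|h|^{J/(16N^2)}.
\]
By the characterization of Besov spaces through finite differences \cite[Chapter 2]{DL}, the derivatives $\partial_{c_i}^lP$ belong to $L^2_{loc}$ for $l<J/(16N^2)$. Here $J$ is arbitrary, and the neighborhood of $c_0$ does not depend on it. By Lemma \ref{lemma leaves}, all the derivatives $\partial_{x_i}^lP$ are bounded. Hence $P$ belongs locally to every Sobolev space, so it is smooth.
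\end{proof}

\begin{oss}\label{oss Psi}
Once $P$ is smooth, so is $S$, and the formula
\[
\Psi\big(\Theta_c(x),c\big)=\big(x,P(x,c)\big)
\]
defines a smooth symplectic map, generated by $S$, with $H\circ\Psi=\alpha(c)$. It is an embedding if the graphs of the $P_c$ are disjoint. This holds for $c\in\Omega_0$, as they have distinct frequencies.
\end{oss}

\begin{proof}[Proof of Theorem \ref{teo LA}]
The level sets of $G$ are $C^1$ Lagrangian submanifolds, tangent to the fields $X_{G_i}$, and $H$ is locally constant on them. By Lemma \ref{lemma Weinstein}, we may assume that $\Lambda$ is a $C^1$ graph in the cotangent bundle of a closed connected manifold $B$. After a cut--off away from $\Lambda$, $H$ is a compactly supported function on $T^*B$.

By the implicit function theorem, a neighborhood of $\Lambda$ is the union of the graphs of closed forms $\mathcal P(\cdot,y)$, where $\mathcal P$ is of class $C^1$ and $G(x,\mathcal P(x,y))=y$. The $N$ forms $\partial_{y_i}\mathcal P(\cdot,y)$ are continuous, closed and pointwise independent. Approximate them by smooth closed forms. The dual vector fields commute and define a transitive action of $\R^N$, so we may take $B=\T^N$.

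Let $c(y)$ be the class of $\mathcal P(\cdot,y)$, that is, the vector of the actions. For $e\neq0$, the vector $Dc(y)e$ is the class of the closed form $D_y\mathcal P(\cdot,y)e$. This form has no zeros, so it is not exact. Thus $y\mapsto c(y)$ is a local $C^1$ diffeomorphism. Using $c$ as a parameter, we obtain a family satisfying (F). Proposition \ref{prop family} and Remark \ref{oss Psi} finish the proof.
\end{proof}

\section{Commuting Hamiltonians and Aubry sets}\label{sez Aubry}

In this section $H$ is a smooth Tonelli Hamiltonian. Aubry sets are invariant by the flows of $C^2$ first integrals \cite{So}. We need a version of this fact for $C^1$ integrals, whose vector fields may fail to be uniquely integrable.

\begin{lemma}\label{lemma invariance}
Let $G$ be a real $C^1$ function defined near $\A_c$, with $\{H,G\}=0$. There is $s_0>0$ such that every integral curve of $X_G$ starting on $\A_c$ remains in $\A_c$ for $|s|\leqslant s_0$.
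\end{lemma}

\begin{proof}
Choose $d,s_0>0$ such that $G$ is defined and $2s_0|X_G|\leqslant d$ on the $d$--neighborhood of $\A_c$. Let $z(s)$ be an integral curve with $z(0)\in\A_c$, and set $z(s,t)=\Phi_H^t(z(s))$. The flow of $H$ is symplectic and preserves $G$, hence it preserves $X_G$. So $z(\cdot,t)$ is an integral curve of $X_G$ starting on $\A_c$, as long as it has not left the $d$--neighborhood. But then it lies in the $d/2$--neighborhood. By continuity this holds for all $t\in\R$. In particular $\partial_sz=X_G$ is bounded, $H=\alpha(c)$ on the surface $z$, and the symplectic form vanishes on this surface.

Let $v$ be as in (K2), set $\pi=p-c-Dv(x)$, and consider the one--form $\beta=\langle\pi,\mathrm dx\rangle$. By convexity there is $\kappa>0$ such that, on $\{H=\alpha(c)\}$,
\begin{equation}\label{eq beta}
\beta(X_H)\geqslant\kappa|\pi|^2+\alpha(c)-H\big(x,c+Dv(x)\big).
\end{equation}
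So $\beta(X_H)$ is nonnegative there, and vanishes exactly on $\A_c$. As $\beta$ differs from the Liouville form by a closed form, Stokes' formula gives
\[
\int_{-t}^{t}\beta(X_H)\big(z(s,\tau)\big)\dd\tau=b(s,t)-b(s,-t),\qquad b(s,t):=\int_0^s\beta(X_G)\big(z(s',t)\big)\dd s'.
\]
The function $b$ is bounded. By \eqref{eq beta}, for each $s$ the uniformly continuous function $t\mapsto\pi(z(s,t))$ is square integrable, so it tends to $0$ as $t\to\pm\infty$. By dominated convergence, $b(s,t)$ tends to $0$ too. Therefore $\beta(X_H)$ vanishes along $z(s,\cdot)$, which means that $z(s)\in\A_c$.
\end{proof}

\begin{prop}\label{prop full}
Let $G=(G_1,\dots,G_N)$ be a $C^1$ submersion defined near $\A_c$, with $\{H,G_i\}=0$. Then $\A_c$ projects onto $\T^N$. On $\A_c$, the matrix $D_pG$ is invertible and $G$ is constant.
\end{prop}

\begin{proof}
For $e\neq0$, set $G_e=\langle e,G\rangle$. By Peano's theorem and Lemma \ref{lemma invariance}, each point of $\A_c$ lies on a $C^1$ curve in $\A_c$ with velocity $X_{G_e}\neq0$. Since $\A_c$ is contained in a Lipschitz graph, this velocity is not vertical. So $D_pG$ is invertible.

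Suppose that some $y$ is not in the projection of $\A_c$, and let $x$ be a nearest point of the projection, in $\R^N$. Choose $e$ with $D_pG_e=y-x$ at the point of $\A_c$ above $x$. The projection of the corresponding curve gets nearer to $y$, which is absurd.

Thus $\A_c$ is the graph of $P=c+Dv$. At almost every $x$ it has a Lagrangian tangent space, and this space contains each $X_{G_e}$. So the differential of $G_e$ vanishes on it. The Lipschitz map $G(\cdot,P)$ has zero derivative almost everywhere, hence is constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo Aubry}]
By Proposition \ref{prop commutation}, assumption {\em (b)} implies {\em (a)}. Assume {\em (a)}. By Proposition \ref{prop full} and the implicit function theorem, a neighborhood of $\A_{c_0}$ is the union of the graphs of maps $\mathcal P(\cdot,y)$, where $\mathcal P$ is of class $C^1$ and $G(x,\mathcal P(x,y))=y$.

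By (K3), the set $\A_c$ lies in this neighborhood for $c$ near $c_0$. By Proposition \ref{prop full} again, it is the graph of some $\mathcal P(\cdot,y(c))$, which is then a closed form of class $c$. The map $c\mapsto y(c)$ is therefore injective, and it is continuous by (K3). By invariance of domain, $\mathcal P(\cdot,y)$ is closed for all $y$ near $y(c_0)$. As in the proof of Theorem \ref{teo LA}, the family $P(x,c)=\mathcal P(x,y(c))$ satisfies (F).

Lemma \ref{lemma Hessian} shows that $D^2\alpha$ is positive definite. So $P$ is smooth by Proposition \ref{prop family}, and Remark \ref{oss Psi} provides the action--angle variables. Finally, by (K3), $u_c$ is unique and $c+Du_c=P(\cdot,c)$.
\end{proof}

We end with two global consequences.

\begin{cor}\label{cor global}\
\begin{itemize}
\item[{\em (i)}] If $H$ has $N$ everywhere independent first integrals of class $C^1$, there is a smooth symplectic diffeomorphism $\Psi$ of $\T^N\times\R^N$ with $H\circ\Psi(\theta,c)=\alpha(c)$.
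\item[{\em (ii)}] If the geodesic flow of a smooth Finsler metric on $\T^N$, $N\geqslant2$, is $C^1$ conjugate to that of a flat Finsler metric, then it is smoothly conjugate to that of a flat Finsler metric.
\end{itemize}
\end{cor}

\begin{proof}
{\em (i)} Theorem \ref{teo Aubry} applies to every class. The tori $\A_c$ are distinct connected components of level sets of the integrals, so they are disjoint. Thus $(x,c)\mapsto(x,P(x,c))$ is an injective local diffeomorphism. It is proper because $\alpha$ is superlinear, so it is onto. We conclude by Remark \ref{oss Psi}.

{\em (ii)} Let $\|p\|_x$ be the dual norm. Pull back the momenta of the flat metric by the conjugacy and extend them by homogeneity. This gives $N$ independent $C^1$ integrals of $\frac12\|p\|_x^2$ outside the zero section. Take a smooth Tonelli Hamiltonian that equals $\frac12\|p\|_x^2$ where $\|p\|_x\geqslant1/2$. Theorem \ref{teo Aubry} applies to all classes with $\alpha(c)>1/8$. For these classes, uniqueness gives $P(\cdot,sc)=sP(\cdot,c)$ and $\alpha(sc)=s^2\alpha(c)$ for $s\geqslant1$. Since $D^2\alpha>0$, the hypersurface $\{\alpha=1/2\}$ is the dual unit sphere of a flat Finsler metric. The map $\Psi$ embeds $\T^N\times\{\alpha=1/2\}$ in the unit cotangent bundle and intertwines the two flows. Its image is open and closed, hence is the whole bundle.
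\end{proof}

\appendix

\section{}\label{app lemmas}

We prove here the two auxiliary lemmas used in Sections \ref{sez graph} and \ref{sez LA}.

\begin{lemma}\label{lemma chain}
Let $f_1,\dots,f_m$ be smooth maps between open subsets of $\R^d$, let $h_i=f_i\circ\dots\circ f_1$, $h_0=\id$, and let $z$ be in the domain of $h_m$. The derivatives of $f_i$ are evaluated at $h_{i-1}(z)$. Let $j\geqslant2$ and assume that
\[
\|Df_{i'}\cdots Df_i\|\leqslant C\quad\hbox{for $i\leqslant i'$,}\qquad\|D^lf_i\|\leqslant C/m\quad\hbox{for $2\leqslant l\leqslant j$.}
\]
Then $\|D^lh_m(z)\|\leqslant C'$ for $1\leqslant l\leqslant j$. If moreover $\|D^lf_i\|\leqslant Cm$ for $l=j+1,\,j+2$, then $\|D^lh_m(z)\|\leqslant C'm^2$ for these two values of $l$. The constant $C'$ depends only on $C$, $j$ and $d$.
\end{lemma}

\begin{proof}
For $l\geqslant2$, the chain rule gives $D^lh_i=Df_i\,D^lh_{i-1}+e_i$. Here $e_i$ is a sum of a bounded number of terms $D^sf_i\,(D^{l_1}h_{i-1},\dots,D^{l_s}h_{i-1})$, with $s\geqslant2$ and $l_1+\dots+l_s=l$. Solving the recursion, we get
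\[
\max_i\|D^lh_i\|\leqslant(1+C)\,m\,\max_i\|e_i\|.
\]
We argue by induction on $l$. If $l\leqslant j$, then $e_i=O(1/m)$. If $l=j+1$ or $l=j+2$, a term with $s\leqslant j$ has at most one factor $D^{l_a}h_{i-1}$ of order greater than $j$, so it is $O(m^{-1}m^2)$. A term with $s>j$ only has such factors of order at most $2$, so it is $O(m)$. In both cases $e_i=O(m)$.
\end{proof}

\begin{lemma}\label{lemma Weinstein}
Let $\Lambda$ be a compact connected Lagrangian submanifold of class $C^1$ in a smooth symplectic manifold $(\mathcal M,\varpi)$. There are a closed manifold $B$ and a smooth symplectic embedding of a neighborhood of $\Lambda$ in $T^*B$ that sends $\Lambda$ onto the graph of a $C^1$ one--form.
\end{lemma}

\begin{proof}
Choose a continuous field of Lagrangian subspaces transverse to $\Lambda$, and approximate it by a smooth Lagrangian subbundle $E$ of $T\mathcal M$, defined near $\Lambda$. Darboux's theorem with parameters gives a smooth family of local symplectic charts $e_z:T_z\mathcal M\to\mathcal M$, with $e_z(0)=z$ and $De_z(0)=I$. The map $(z,v)\mapsto e_z(v)$ is a $C^1$ embedding of a small disc bundle of $E|_\Lambda$ onto a neighborhood of $\Lambda$. This property is stable under $C^1$--small perturbations. So, if $B$ is a smooth submanifold $C^1$--close to $\Lambda$, the disc bundle of $E|_B$ with the same radius is also embedded onto a neighborhood of $\Lambda$. We obtain a smooth fibration $\pi$ of this neighborhood over $B$, with Lagrangian fibers, of which $\Lambda$ is a $C^1$ section.

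The Hamiltonian flows of the functions $w\circ\pi$ commute. They define a local, locally free action of $T_b^*B$ on the fiber over $b$. Let $s$ be a smooth section, uniformly close to $\Lambda$. Then $(b,p)\mapsto p\cdot s(b)$ is a smooth diffeomorphism from a neighborhood of the zero section of $T^*B$ onto a neighborhood of $\Lambda$. With the appropriate sign for the action, it pulls $\varpi$ back to the sum of the canonical form and of the lift of $s^*\varpi$. The latter form is exact, as $s$ is homotopic to the Lagrangian section $\Lambda$. A fiberwise translation by a primitive removes it.
\end{proof}

\section{}\label{app commutation}

For a convex Hamiltonian $G$, we denote by $\LO_G(s)$ its Lax--Oleinik semigroup on $C(\T^N)$. Thus $\LO_G(s)w$ is the viscosity solution of $\partial_su+G(x,Du)=0$ with initial datum $w$. Each $\LO_G(s)$ is nonexpansive for the uniform norm, see \cite{DZ}.

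\begin{prop}\label{prop commutation}
Let $H$ be a smooth Tonelli Hamiltonian and let $G$ be a convex Hamiltonian such that $\LO_G(s)\LO_H(t)=\LO_H(t)\LO_G(s)$ for all $s,t>0$. Then $G$ is constant along the orbits of $H$. If $G$ is differentiable in $p$, then it is of class $C^1$.
\end{prop}

\begin{proof}
For $w$ smooth, we have
\begin{equation}\label{eq generator}
\LO_G(s)w=w-s\,G(\cdot,Dw)+o(s)\qquad\hbox{uniformly, as $s\to0^+$.}
\end{equation}
Indeed, if $\gamma$ is smooth and within $\eta$ of $G(\cdot,Dw)$, the functions $w-s(\gamma+2\eta)$ and $w-s(\gamma-2\eta)$ are a subsolution and a supersolution for small $s$.

Given $(x,p)$, choose a smooth $w$ with $Dw(x)=p$. For small $t>0$, the method of characteristics shows that $w_t=\LO_H(t)w$ is smooth, that $\Phi_H^t(x,p)=(y,Dw_t(y))$ for some $y$, and that $x$ is the only minimizing initial point in the Lax--Oleinik formula for $w_t(y)$. By \eqref{eq generator} and by the uniqueness of the minimizer,
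\begin{align*}
\big(\LO_H(t)\LO_G(s)w\big)(y)&=w_t(y)-s\,G(x,p)+o(s),\\
\big(\LO_G(s)\LO_H(t)w\big)(y)&=w_t(y)-s\,G\big(y,Dw_t(y)\big)+o(s).
\end{align*}
Hence $G(\Phi^t_H(x,p))=G(x,p)$ for all small $t>0$. Along any orbit, $G$ is thus continuous with zero right derivative, so it is constant.

Assume that $G$ is differentiable in $p$. By convexity, $D_pG$ is continuous in $(x,p)$. Since $D^2_pH>0$, near any given point and for $t$ small, $x$ and $y=x_t(x,p)$ are smooth coordinates. Let $p(x,y)$ and $p'(x,y)$ be the initial and final momenta. In these coordinates, $G$ equals both $G(x,p(x,y))$ and $G(y,p'(x,y))$. The first expression has continuous derivatives in $y$, and the second one has continuous derivatives in $x$. So $G$ is of class $C^1$.
\end{proof}

\end{document}
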